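\documentclass[a4paper]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{Proof}{\par\medskip\noindent{\em Proof.} \rm}{\hfill$\square$\par\medbreak}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Gsc}{\mathbf{G}^{\mathrm{sc}}}
\newcommand{\Gad}{\mathbf{G}^{\mathrm{ad}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rb}{\overline{\rho}}

\begin{document}
\title{On the inverse Galois problem for simple groups of type $E_7$ in a fixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
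We prove that for every prime $\ell$, including $2$ and $3$, the finite simple group $E_7(\ell^k)$
is a Galois group over $\Q$ for infinitely many $k$. Results of this kind were known for classical
groups and for $G_2$, by work of Wiese and of Khare, Larsen and Savin. Their method needs a
functorial transfer which is not available for $E_7$. We instead lift a representation with soluble
image at an auxiliary prime, and pass to the prime $\ell$ by potential automorphy.
\end{abstract}

\section{Introduction}
Let $\ell$ be a prime, let $X$ be a Dynkin type, and write $X(\ell^k)$ for the untwisted finite
simple group of type $X$ over $\F_{\ell^k}$. We say that $X$ {\sl occurs in characteristic $\ell$}
if $X(\ell^k)$ is a Galois group over $\Q$ for infinitely many $k$. Every type is expected to occur
in every characteristic. The rigidity method is badly suited to this question, as the fields of
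definition of the covers it produces tend to grow with $k$.

The first case to be settled was $A_1$, which Wiese~\cite{Wie} treated using modular forms. Khare,
Larsen and Savin (\cite{KLS1},~\cite{KLS2}) then showed that $C_n$ and $G_2$ occur in every
characteristic, and that $B_n$ occurs when $\ell\equiv3,5\pmod 8$; there are partial results for
$D_n$ in~\cite{Ze}. These proofs start from an automorphic form with prescribed local components and
transfer it to a general linear group.

For the larger exceptional groups, the known results concern prime fields of varying characteristic.
Yun~\cite{Yun} constructed motivic Galois representations with monodromy groups of types $E_7$ and
$E_8$, and realised $E_8(\ell)$ for large $\ell$ (see also~\cite{GM}). Boxer, Calegari, Emerton,
Levin, Madapusi Pera and Patrikis~\cite{BCELMP} constructed compatible systems of type $E_6$, and
realised $E_6^{\mathrm{sc}}(\F_\ell).2$ for a set of primes $\ell$ of positive density. As far as we
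know, no exceptional type other than $G_2$ has been shown to occur in even one characteristic. In
this paper we show that $E_7$ occurs in all of them.

\subsection*{Changing the prime}
As in Wiles's switch between $3$ and $5$ (\cite{Wil}, chapter~5), we use a compatible system to
join a residual representation with soluble image to one with insoluble image. We write down a
soluble representation modulo a large prime $p$, with values in the normaliser of a maximal torus of
$E_7$. We lift it by the method of Khare and Wintenberger~\cite{KW1}, and use~\cite{BLGGT} to place
the lift in a $56$-dimensional compatible system. This way of producing compatible systems is that
of~\cite{BCELMP}; see also Tang (\cite{Ta1},~\cite{Ta2}). Our task is to control the image modulo a
prime $\ell$ which is given in advance, and there are two difficulties.

The first is to make the image large. For this, \cite{KLS1} adapts the good dihedral primes
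of~\cite{KW2}: one imposes metacyclic ramification at a prime $q$ which splits completely in all
fields of bounded degree and given ramification. Here, however, the Frobenius at $q$ must map to an
element of order $14$ in the Weyl group, so $q$ is far from split in a field of bounded degree. We
reconcile the two demands by ramifying that field at $p$ and choosing a lift which is crystalline
at $p$. The ramification at $p$ is then invisible at $\ell$.

The second is to obtain the simple group, and not its extension by a diagonal automorphism. The
difference is measured by a quadratic character. We show that it is trivial by prescribing the
representation at some Steinberg primes and at two wildly ramified primes. (Wild ramification at $2$
is used for a similar purpose in~\cite{KLS2}, and accounts for the congruence condition there.)

\subsection*{Notation}
We write $G_F$ for the absolute Galois group of a field $F$, and $G_v\supset I_v$ for decomposition
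and inertia groups of $G_\Q$ at a prime $v$. All representations are continuous, and `unramified'
refers to finite places only. The $p$-adic cyclotomic character is $\epsilon$, and $\omega$ is the
Teichm\"uller lift of its reduction.

Let $\Gsc$ be the split simply connected group of type $E_7$ over $\Z$, with split maximal torus $T$
and Weyl group $W$, and let $V$ be its $56$-dimensional representation. The weights of $V$ have
multiplicity one, and every root is a difference of two of them. The group $W$ is the full symmetry
group of the set of weights, and has order $2^{10}\cdot3^4\cdot5\cdot7$. We put
$$\G=\mathbb{G}_m\cdot\Gsc\subset\mathrm{GSp}(V),\qquad\Gad=\G/\mathbb{G}_m\subset\mathrm{PGL}(V),$$
and write $\nu:\G\rightarrow\mathbb{G}_m$ for the multiplier. Eigenvalues and irreducibility refer
to the action on $V$ unless we say otherwise, and the {\sl projective image} of a representation
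into $\G$ is its image in $\Gad$. The simple group $E_7(Q)$ is the derived subgroup of $\Gad(\F_Q)$.
It has index $\gcd(2,Q-1)$, and
\begin{equation}\label{order}
\#\Gad(\F_Q)=Q^{63}\prod_{d\in\{2,6,8,10,12,14,18\}}(Q^d-1).
\end{equation}

\subsection*{Summary of results}
Our main result is the following.

\begin{theorem}\label{main}
Let $\ell$ be any prime and $t$ any positive integer. Then the finite simple group $E_7(\ell^k)$ is a
Galois group over $\Q$ for some multiple $k$ of $t$.
\end{theorem}

The same follows over every number field (Corollary~\ref{numberfield}). We deduce the theorem from a
more precise statement.

\begin{theorem}\label{main2}
With $\ell$ and $t$ as above, there is a representation
$$\rho_\ell:G_\Q\longrightarrow\G(\overline\Z_\ell)$$
with Zariski dense image, belonging to a potentially automorphic, strictly compatible system, whose
reduction has projective image isomorphic to $E_7(\ell^k)$ for some multiple $k$ of $t$.
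\end{theorem}

\section{Subgroups of $E_7$}\label{groups}

The aim of this section is a criterion, uniform in the characteristic, for a subgroup of $\Gad$ to
be large. We fix for the moment a prime $p>7$ and an integer $q$ of order $14$ modulo $p$. Algebraic
groups are reduced, and are taken over an algebraically closed field of characteristic different
from $p$.

\begin{definition}\rm
A group has {\sl property $(*)$} if it contains an element $s$ of order $p$ which is conjugate in
that group to $s^q$.
\end{definition}

\begin{lemma}\label{fourteen}
Let $H$ be a connected linear algebraic group of rank at most $7$ with property $(*)$. Then the
quotient of $H$ by its unipotent radical is simple of type $B_7$, $C_7$ or $E_7$.
\end{lemma}

\begin{Proof}
The unipotent radical has no $p$-torsion, so we may assume that $H$ is reductive. Let $Y$ be a
maximal torus containing $s$. Elements of $Y$ which are conjugate in $H$ are conjugate under the Weyl
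group, so some element $w$ of the Weyl group has $q$ as an eigenvalue on $Y[p]$. The order of $w$ is
prime to $p$, because the rank is at most $7$. Hence the characteristic polynomial of $w$ on $X_*(Y)$
is divisible by the $14$th cyclotomic polynomial.

Take an eigenvector in $X_*(Y)\otimes\mathbb{C}$ whose eigenvalue has order $14$. Some basic
invariant of the Weyl group is non-zero on it, and the degree of that invariant is divisible by $14$.
The only irreducible root systems of rank at most $7$ with such a degree are $B_7$, $C_7$ and $E_7$.
As these have rank $7$, there is no room for any other factor.
\end{Proof}

\begin{corollary}\label{connected}
\begin{enumerate}
\item A connected closed subgroup $H$ of $\Gad$ with property $(*)$ is equal to $\Gad$.
\item In characteristic $0$, let $H\subset\GL(V)$ be a connected reductive group with property $(*)$
and with maximal torus $\mathbb{G}_m\cdot T$. Then $H$ is conjugate to $\G$.
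\end{enumerate}
\end{corollary}

\begin{Proof}
Apply the lemma to $H$ in the first case and to $H/\mathbb{G}_m$ in the second (the element $s$ is
not scalar, since $s\neq s^q$). In the first case a maximal torus of $H$ is therefore maximal in
$\Gad$. In the second, the Weyl group of $H$ permutes the weights of $V$. So in both cases the Weyl
group of $H$ embeds in $W$. The Weyl groups of $B_7$ and $C_7$ have order divisible by $2^{11}$, so
the type is $E_7$. The first part follows by comparing dimensions. The second follows because $V$ is
the only non-trivial representation of $\Gsc$ of dimension at most $56$.
\end{Proof}

To pass to finite groups, we use the following result of Larsen and Pink (\cite{LP2}, Theorems~0.5
and~0.6).

\begin{theorem}\label{LP}
There is a representation $U$ of $\Gad$ on a free $\Z$-module of finite rank with the following
property. Let $\ell$ be any prime, and let $\Gamma\subset\Gad(\overline\F_\ell)$ be a finite subgroup
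such that every $\Gamma$-stable subspace of $U\otimes\overline\F_\ell$ is stable under $\Gad$. Then
$\Gamma$ lies between the group of fixed points of a Frobenius map of $\Gad$ and the derived subgroup
of that group.
\end{theorem}

The diagram $E_7$ has no symmetry, so the group of fixed points is isomorphic to
$\Gad(\F_{\ell^k})$ for some $k$.

The stabilisers in $\Gad$ of subspaces of $U$, and of subspaces of the adjoint representation, are
the geometric fibres of group schemes of finite type over finitely many Grassmannians over $\Z$.
Their numbers of connected components are therefore bounded. We fix a bound $J\geq14$. It is an
absolute constant, independent of $\ell$, $p$ and $q$.

\begin{proposition}\label{large}
\begin{enumerate}
\item Let $\Gamma\subset\Gad(\overline\Q_p)$ be an infinite compact subgroup, all of whose open
normal subgroups of index at most $J$ have property $(*)$. Then $\Gamma$ is Zariski dense.
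\item Let $\ell\neq p$, and let $\Gamma\subset\Gad(\overline\F_\ell)$ be a finite subgroup, all of
whose normal subgroups of index at most $J$ have property $(*)$. Then $\Gamma$ is isomorphic to
$E_7(\ell^k)$ or to $\Gad(\F_{\ell^k})$ for some $k$.
\end{enumerate}
\end{proposition}

\begin{Proof}
Suppose that $\Gamma$ preserves a subspace of $U$ or of the adjoint representation, and let $H$ be
the stabiliser of this subspace. Then $\Gamma\cap H^0$ is open and normal in $\Gamma$, of index at
most $J$. So $H^0$ has property $(*)$, and $H=\Gad$ by Corollary~\ref{connected}. The second part now
follows from Theorem~\ref{LP}. For the first, take the subspace to be the Lie algebra of the Zariski
closure of $\Gamma$; we have shown that it is a non-zero ideal of a simple Lie algebra.
\end{Proof}

\section{The residual representation}\label{seed}

From now on $\ell$ and $t$ are fixed. In this section we construct the soluble representation which
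we shall lift. We choose the following primes, in order.
\begin{itemize}
\item A prime $m$ modulo which $\ell$ has order $2520\,t$. It exists by Zsigmondy's theorem, and
$m>2520$.
\item A prime $p>\max(J,m,\ell)$ with $p\equiv15\pmod{196}$. Then $b=(p-1)/14$ is an integer prime
to $14$.
\item Primes $r_1,r_2>p$ with
$$r_1\equiv1,\quad r_2\equiv-1\pmod p,\qquad r_i\equiv1\pmod4,\qquad r_i\equiv-1\pmod{49}.$$
If $\ell$ is odd, we also ask that both be quadratic non-residues modulo $\ell$. (For $\ell=7$ this
is automatic.)
\end{itemize}
Let $\chi_r$ be the character of $\Q(\sqrt{r_1r_2})$, and let $\psi$ be a character of order $7$ and
conductor $49$ with values in $\Z_p^\times$. We put
$$\eta=\omega^b\chi_r\psi:G_\Q\longrightarrow\mu_{14}(\Z_p).$$
This character is odd. Writing $\kappa$ for the unramified quadratic character of a local Galois
group, we have
\begin{equation}\label{etalocal}
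\eta|_{G_{r_1}}=\chi_r|_{G_{r_1}},\qquad\eta|_{G_{r_2}}=\kappa\,\chi_r|_{G_{r_2}}.
\end{equation}

We next describe a finite subgroup of the normaliser of $T$. The subsystem $A_7\subset E_7$ gives a
homomorphism $\mathrm{SL}_8\rightarrow\Gsc$ with kernel $\mu_2$, carrying the diagonal torus onto
$T$. The restriction of $V$ is the sum of the exterior square of the standard representation and its
dual, so the weights of $V$ are $\pm(e_i+e_j)$ for $1\leq i<j\leq8$.

\begin{lemma}\label{theta}
There is an element $\theta\in\G(\overline\Z_p)$ of order $2$ which acts on $T$ by inversion and
commutes with the image of $\mathrm{SO}_8$.
\end{lemma}

\begin{Proof}
The Chevalley involution of $\Gsc$ is inner, so it is conjugation by some
$\theta\in\G(\overline\Z_p)$ with $\theta^2$ scalar. It preserves the image of $\mathrm{SL}_8$. There
it differs from $g\mapsto{}^tg^{-1}$ by an automorphism which fixes $T$ pointwise, that is, by
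conjugation by an element of $T(\overline\Z_p)$. Multiplying $\theta$ by an element of $T$ does not
change $\theta^2$, so we may assume that $\theta$ induces $g\mapsto{}^tg^{-1}$. Finally, we multiply
$\theta$ by a scalar.
\end{Proof}

The affine group $\F_8\rtimes\F_8^\times$ acts on eight points, doubly transitively and by even
permutations. We embed it in $\Gsc$ by permutation matrices, and set
$$\Delta=(\F_8\rtimes\F_8^\times)\times\langle\theta\rangle=\F_8\rtimes\langle w\rangle,$$
where $w$ is the product of $\theta$ and a generator of $\F_8^\times$. This group has order $112$,
embeds in $W$, and is transitive on the $56$ weights. We identify $\langle w\rangle$ with
$\mu_{14}(\Z_p)$, so that $\eta$ may be regarded as a homomorphism to $\langle w\rangle$, and $-1$
corresponds to $\theta$.

\begin{lemma}\label{approx}
Let $A$ be a finite $G_\Q$-module of squarefree exponent, split by a Galois extension $L/\Q$ of degree
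prime to $\#A$. For any finite set of places $\Sigma$, the map
$H^1(G_\Q,A)\rightarrow\bigoplus_{v\in\Sigma}H^1(G_v,A)$ is surjective.
\end{lemma}

\begin{Proof}
The module $A$ is a direct summand of $\mathrm{Ind}_{G_L}^{G_\Q}A$. By Shapiro's lemma, the assertion
for the induced module is the Grunwald--Wang theorem for $L$. The special case does not arise, as the
exponent is squarefree.
\end{Proof}

Call an element of $T$ {\sl generic} if its $56$ eigenvalues are distinct. If $r$ is a prime greater
than $\binom{56}{2}=1540$, then $T[r]$ contains a generic element, since $\F_r^7$ is not a union of
$1540$ hyperplanes.

\begin{proposition}\label{rho0}
There is a representation $\rho_0:G_\Q\rightarrow\G(\overline\Z_p)$, whose image normalises $T$ and
is finite of order prime to $p$, with the following properties.
\begin{enumerate}
\item The character $\eta$ factors through $\rho_0$, and $\eta^7$ is the only quadratic character
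which does so.
\item The reduction of $\rho_0$ is absolutely irreducible on $G_{\Q(\zeta_p)}$.
\item Complex conjugation acts on $T$ by inversion. If $\eta(g)$ has order $14$, then $g$ acts on
$X_*(T)$ with characteristic polynomial $x^7+1$.
\item The restriction $\rho_0|_{G_p}$ is conjugate to $\eta:G_p\rightarrow\langle w\rangle$.
\item For $i=1,2$, the group $\rho_0(G_{r_i})=\rho_0(I_{r_i})$ is dihedral of order $2r_i$. It is
generated by a generic element of $T[r_i]$ and an involution which inverts $T$.
\item There is a prime $u\neq\ell,p$ such that $\rho_0(I_u)$ is generated by a generic element of
$T[m]$.
\end{enumerate}
\end{proposition}

\begin{Proof} We lift $\eta$ in two steps.

\noindent{\em Step I:} Regard $\F_8$ as a $G_\Q$-module through $\eta$; it is split by a field of
degree $7$. Lemma~\ref{approx} gives a class in $H^1(G_\Q,\F_8)$ which is trivial at $\infty$, $p$,
$r_1$ and $r_2$, and ramified at some prime $u'$ where $\eta$ is unramified and trivial. This defines
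a lift $\delta:G_\Q\rightarrow\Delta$ of $\eta$ which is conjugate to $\eta$ at those four places.

The group $G_{\Q(\zeta_p)}$ contains $I_7$, $I_{r_1}$ and $I_{u'}$. The images of the first two under
$\eta$ generate $\langle w\rangle$. The group $\delta(I_{u'})$ is a non-trivial subgroup of $\F_8$,
which is an irreducible $\langle w\rangle$-module. Hence $\delta(G_{\Q(\zeta_p)})=\Delta$.

\noindent{\em Step II:} Regard $B=T[mr_1r_2]$ as a $G_\Q$-module through $\delta$. We specify local
classes as follows. At $p$ we take the trivial class. We choose a prime $u\neq\ell$ with
$u\equiv1\pmod m$ and $\delta(G_u)=1$, and take a homomorphism $G_u\rightarrow B$ which maps $I_u$
onto the subgroup generated by a generic element of $T[m]$.

By (\ref{etalocal}), the character $\eta|_{G_{r_i}}$ cuts out a ramified quadratic extension
$K_i/\Q_{r_i}$. Its Galois group acts by $-1$ on the quotient $U^1/U^2\cong\F_{r_i}$ of the principal
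units. As $r_i$ is odd, local class field theory embeds $K_i$ in a dihedral extension of $\Q_{r_i}$
of degree $2r_i$. This is totally ramified, since its inertia group is normal and contains an
involution. Identifying its Galois group with $\langle s_i\rangle\rtimes\langle\theta\rangle$, for a
generic $s_i\in T[r_i]$, gives a class in $H^1(G_{r_i},B)$.

By Lemma~\ref{approx}, there is a lift $\rho_0:G_\Q\rightarrow B\rtimes\Delta$ of $\delta$ which
realises these four classes. It satisfies 4, 5 and 6 by construction. Property~1 holds because $B$
has odd order and $\Delta^{\mathrm{ab}}=\langle w\rangle$.

For property~2, a subspace stable under $G_{\Q(\zeta_p)}$ is stable under $I_u$, so it is a sum of
weight spaces, and $\Delta$ permutes these transitively. For property~3, complex conjugation is sent
to $\theta$ by $\delta$. If $\eta(g)$ has order $14$, then $\delta(g)$ is the product of $\theta$ and
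a $7$-cycle, and a $7$-cycle has characteristic polynomial $x^7-1$ on $X_*(T)$.
\end{Proof}

Let $\cO$ be the ring of integers in a sufficiently large finite extension of $\Q_p$, with
uniformiser $\varpi$ and residue field $\F$. We write $\rb:G_\Q\rightarrow\G(\F)$ for the reduction
of $\rho_0$, and $\mathfrak g^0$ for the Lie algebra of $\Gsc$ over $\F$. The latter is a self-dual
submodule of $\mathfrak{sl}(V)$, so property~2 gives
\begin{equation}\label{H0}
H^0(G_\Q,\mathfrak g^0)=H^0(G_\Q,(\mathfrak g^0)^*(1))=0.
\end{equation}
A complex conjugation $c$ acts by $-1$ on the Lie algebra of $T$, and exchanges opposite root spaces.
If $x\in V$ is a weight vector, then $cx$ has the opposite weight, so $\langle x,cx\rangle\neq0$;
also $\langle cx,c^2x\rangle=-\langle x,cx\rangle$. Thus $\rb$ is odd, in the sense that
\begin{equation}\label{odd}
\dim(\mathfrak g^0)^{c=1}=63\qquad\mbox{and}\qquad\nu(\rho_0(c))=-1.
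\end{equation}

\section{The deformation problem}\label{problem}

We now choose the places at which our lift may ramify, and its behaviour there. Let $E$ be the field
cut out by $\rho_0$. Let $S_0$ consist of $\ell$ and the primes {\it other than $p$} which ramify in
$E$; it contains $7$, $r_1$, $r_2$ and $u$.
\begin{itemize}
\item If $\ell=2$, we put $P=\emptyset$. If $\ell$ is odd, consider the finitely many quadratic
characters of $G_\Q$ which are unramified outside $S_0$ and non-trivial on $G_{E(\zeta_{p\ell})}$.
For each of them, choose a prime which splits completely in $E(\zeta_{p\ell})$ and at which the
character takes the value $-1$. Let $P$ be the set of these primes.
\item Let $M$ be the compositum of all Galois extensions of $\Q$ of degree at most $J$ which are
unramified outside $S_0\cup P$. It is a number field, by Hermite's theorem. It is unramified at $p$,
so $M\cap\Q(\zeta_p)=\Q$. We may therefore choose a prime $q\notin S_0\cup P$ which splits completely
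in $M$ and has order $14$ modulo $p$.
\end{itemize}
We put $S=S_0\cup P\cup\{p,q\}$. From here on, property $(*)$ refers to these primes $p$ and $q$.

The reduction of $w$ is semisimple of order $14$. By Proposition~\ref{rho0}(4), there are thus a
split maximal torus $T'$ of $\G$ over $\cO$ and a cocharacter $\lambda_0$ of $T'$ such that
$\rb|_{G_p}$ is the reduction of $\lambda_0\circ\eta$. Put $a=\langle\nu,\lambda_0\rangle$. Both
$\nu\circ\rho_0$ and $\eta^a$ factor through $\langle w\rangle$, and they agree on $G_p$, which maps
onto $\langle w\rangle$; so they are equal. We define
$$\mu=(\epsilon^b\chi_r\psi)^a,\qquad\rho_1=\rho_0\otimes(\epsilon/\omega)^{ab/2},$$
taking the square root in $1+p\Z_p$. Then $\rho_1$ lifts $\rb$ and has multiplier $\mu$. By
(\ref{odd}), the character $\mu$ is odd. In particular $a\neq0$, and $\mu$ has infinite order.

For each $v\in S$ we define a lift $\sigma_v:G_v\rightarrow\G(\cO)$ of $\rb|_{G_v}$ with multiplier
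$\mu$. We write $\phi_v$ for a lift of arithmetic Frobenius, and $\tau_v$ for a generator of tame
inertia.
\begin{itemize}
\item For $v\in S_0$, we take $\sigma_v=\rho_1|_{G_v}$.
\item For $v=p$, we take
$$\sigma_p=\lambda_0(\epsilon^b\chi_r\psi)\,\lambda_1(\epsilon^{p-1}),$$
where $\lambda_1$ is a cocharacter of $T'\cap\Gsc$. This is a sum of $56$ crystalline characters. As
the weights of $V$ are distinct, we can choose $\lambda_1$ so that any two of the Hodge--Tate weights
differ by at least $2$.
\item For $v=q$, note that $\chi_r\psi$ factors through $\mathrm{Gal}(M/\Q)$. Hence
$\eta(\phi_q)\equiv q^b\pmod p$ has order $14$. Since $q^7\equiv-1\pmod p$,
Proposition~\ref{rho0}(3) gives an element $s\in T$ of order $p$ with
$\rho_1(\phi_q)s\rho_1(\phi_q)^{-1}=s^q$. It reduces to the identity modulo $\varpi$. We take the
tame representation with $\sigma_q(\phi_q)=\rho_1(\phi_q)$ and $\sigma_q(\tau_q)=s$.
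\item For $v\in P$, the element $\rho_1(\phi_v)$ is scalar, and $v$ has a square root in $1+p\Z_p$.
Let $X$ be the sum of the simple root vectors, and $h$ the sum of the positive coroots. We take the
tame representation with $\sigma_v(\phi_v)=\rho_1(\phi_v)h(\sqrt v)$ and
$\sigma_v(\tau_v)=\exp(pX)$.
\end{itemize}

For $v\in S$, consider the ring of~\cite{BG} which classifies $\G$-valued lifts of $\rb|_{G_v}$ with
multiplier $\mu$ and with the inertial type of $\sigma_v$ (and, for $v=p$, its Hodge type). Let $R_v$
be the quotient corresponding to an irreducible component through $\sigma_v$. It is a domain, flat
over $\cO$.

\begin{lemma}\label{local}
Let $\sigma$ be a $\overline\Q_p$-point of $R_v$.
\begin{enumerate}
\item If $v\in S_0\cup\{q\}$, then $\sigma|_{I_v}$ is conjugate to $\sigma_v|_{I_v}$.
\item If $v=p$, then $\sigma$ is crystalline and ordinary.
\item If $v=r_1$ or $r_2$, then $\sigma$ is conjugate to $\sigma_v$.
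\item If $v\in P$, then $\sigma(I_v)$ is unipotent, and the ratio of any two eigenvalues of
$\sigma(\phi_v)$ is an integral power of $v$.
\end{enumerate}
\end{lemma}

\begin{Proof}
There is a Weil--Deligne representation over $R_v[1/p]$, whose Frobenius $\Phi$ and monodromy
operator $N$ satisfy $\mathrm{Ad}(\Phi)N=vN$. In the first two cases, $\det(\mathrm{Ad}(\Phi)-v)$
does not vanish at $\sigma_v$. Indeed, $\mathrm{Ad}(\Phi)$ has finite order there in the first case,
and has no eigenvalue of valuation $\pm1$ in the second. As $R_v$ is a domain, $N=0$. This proves
the first part, and shows that all points of $R_p$ are crystalline.

The generic fibre of the crystalline lifting ring for $\GL_{56}$ with given distinct Hodge--Tate
weights is regular~\cite{Ki}, and the ordinary points form a union of its components (\cite{Ge}; see
also \cite{BLGGT}, \S1.4). Since $\sigma_p$ is ordinary, the second part follows.

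For the third, Proposition~\ref{rho0}(5) shows that $(\mathfrak g^0)^{I_v}=0$: a generic element
fixes only the Lie algebra of $T$, on which the involution acts by $-1$. By local duality and the
Euler characteristic formula, $H^1(G_v,\mathfrak g^0)=0$. So any two lifts with multiplier $\mu$ are
conjugate.

For the fourth, the inertial type is trivial, so inertia acts unipotently. The nilpotent element $N$
is regular at $\sigma_v$, and hence at a geometric generic point, where we may conjugate it to $X$.
Then $\Phi$ lies in $h(\sqrt v)Z_\G(X)$. The group $Z_\G(X)$ is the product of the scalars and a
subgroup of the unipotent radical of the standard Borel subgroup. The characteristic polynomial of
$\Phi$ on $\mathrm{End}(V)$ is therefore that of $h(\sqrt v)$, and this persists at every point. Its
roots are integral powers of $v$, since differences of weights lie in the root lattice.
\end{Proof}

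\section{Lifting and changing the prime}\label{lifting}

In this section we find a global lift with these local properties, and then its $\ell$-adic
companion. The automorphic input is contained in the following theorem. The first part is
Proposition~3.3.1 of~\cite{BLGGT} combined with Theorem~2.4.2 there (a result of Thorne~\cite{Th}).
The second is Corollary~4.5.2 and Theorem~5.5.1 of~\cite{BLGGT}, which apply because ordinary
crystalline representations are potentially diagonalisable.

\begin{theorem}\label{blggt}
Let $n$ be even, let $p\geq2(n+1)$, and let $\mu:G_\Q\rightarrow\cO^\times$ be an odd character,
crystalline at $p$. Let $\overline r:G_\Q\rightarrow\mathrm{GSp}_n(\F)$ have multiplier
$\overline\mu$ and be absolutely irreducible on $G_{\Q(\zeta_p)}$. Let $S\ni p$ be a finite set
outside which both are unramified. Suppose that $\overline r|_{G_v}$ has a symplectic lift with
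multiplier $\mu$ for each $v\in S$, the lift at $p$ being ordinary and crystalline with a set
$\mathcal H$ of $n$ distinct Hodge--Tate weights.
\begin{enumerate}
\item There is an imaginary CM field $F$, with $\overline r|_{G_F}$ absolutely irreducible, such that
the following ring $R_F$ is finite over $\cO$: the universal ring for $\mu$-polarised deformations of
$\overline r|_{G_F}$ which are unramified outside $S$, and semistable and ordinary with weights
$\mathcal H$ above $p$. (The local conditions are defined by reduced, $\cO$-flat lifting rings.)
\item Let $r:G_\Q\rightarrow\mathrm{GSp}_n(\overline\Z_p)$ be a lift with multiplier $\mu$ which is
unramified outside $S$, and ordinary and crystalline with weights $\mathcal H$ at $p$. Then $r$
becomes automorphic, and remains irreducible, over a totally real Galois extension of $\Q$. Moreover,
$r$ belongs to a strictly compatible system of semisimple representations of $G_\Q$.
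\end{enumerate}
\end{theorem}

We have verified all the hypotheses for $\overline r=\rb$ and $n=56$.

\begin{proposition}\label{lift}
There is a lift $\rho:G_\Q\rightarrow\G(\overline\Z_p)$ of $\rb$ with multiplier $\mu$, unramified
outside $S$, whose restriction to $G_v$ is a point of $R_v$ for every $v\in S$.
\end{proposition}

\begin{Proof}
By (\ref{H0}), the $\G$-valued deformations with these properties have a universal ring $R$. The
representation $\rb$ satisfies (\ref{H0}) and (\ref{odd}), and the Hodge type at $p$ is regular.
Under these hypotheses, Bellovin and Gee prove that $R$ has Krull dimension at least one (\cite{BG},
Theorem~B and \S4.2; the local rings are equidimensional, and the bound holds for any choice of
components). So it suffices to show that $R$ is finite over $\cO$, for it then has a
$\overline\Z_p$-point.

By Lemma~\ref{local}(2), restriction to $G_F$ gives a homomorphism $R_F\rightarrow R$. Let $A$ be a
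quotient of $R/\varpi$ which is a domain, and let $\rho_A$ be the corresponding deformation. The
image of $R_F$ in $A$ is a finite local domain, so it is $\F$. Hence $\rho_A|_{G_F}$, and with it
$\rho_A$, has finite image. The traces of $\rho_A$ are then algebraic over $\F$, so they lie in $\F$
and agree with those of $\rb$.

As $\rb$ is absolutely irreducible, it follows that $\rho_A$ is conjugate to $\rb$ in $\GL_{56}(A)$.
So $\rho_A$ factors through $\mathrm{Gal}(E/\Q)$. This group has order prime to $p$, and so $\rho_A$
is also trivial as a $\G$-valued deformation. Therefore $A=\F$. Thus $R/\varpi$ is Artinian, as
required.
\end{Proof}

Fix such a lift $\rho$, and an isomorphism $\iota:\overline\Q_p\rightarrow\overline\Q_\ell$. By
Theorem~\ref{blggt}(2) there is a semisimple representation
$\rho_\ell:G_\Q\rightarrow\GL_{56}(\overline\Q_\ell)$, in the same compatible system, such that
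\begin{equation}\label{WD}
\mathrm{WD}(\rho_\ell|_{G_v})^{\mathrm{F\mbox{-}ss}}\cong
\iota\,\mathrm{WD}(\rho|_{G_v})^{\mathrm{F\mbox{-}ss}}\qquad\mbox{for all }v\neq p,\ell.
\end{equation}

\begin{lemma}\label{unram}
The representation $\rho_\ell$ is unramified outside $S_0\cup P\cup\{q\}$.
\end{lemma}

\begin{Proof}
In view of (\ref{WD}), only the prime $p$ needs attention. Let $F'/\Q$ be the totally real field of
Theorem~\ref{blggt}(2), and let $F''$ be the fixed field of a decomposition group at $p$ in
$\mathrm{Gal}(F'/\Q)$. Then $F'/F''$ is soluble, and $F''$ has a place $v$ with $F''_v=\Q_p$. By
soluble descent (\cite{BLGGT}, Lemma~2.2.2), the restriction $\rho|_{G_{F''}}$ is attached to a
regular algebraic, essentially self-dual, cuspidal representation $\pi$. As $\rho$ is crystalline,
local-global compatibility at $p$ (\cite{Ca}) shows that $\pi_v$ is unramified. By (\ref{WD}) and the
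Chebotarev density theorem, $\rho_\ell|_{G_{F''}}$ is an $\ell$-adic representation attached to $\pi$.
It is therefore unramified at $v$.
\end{Proof}

\section{Images of the Galois representations}\label{images}

We now apply the results of section~\ref{groups}. By Lemma~\ref{local}(1) and (\ref{WD}), each of
$\rho(I_q)$ and $\rho_\ell(I_q)$ is generated by a non-scalar element of order $p$, which Frobenius
conjugates to its $q$th power. So the images of $G_q$ under $\rho$ and $\rho_\ell$ have property
$(*)$, and so do the projective images.

\begin{lemma}\label{deep}
Let $L/\Q$ be a Galois extension of degree at most $J$, unramified outside $S_0\cup P\cup\{q\}$, and
fixed by the kernel of $\rho$ or of $\rho_\ell$. Then $G_q\subset G_L$.
\end{lemma}

\begin{Proof}
The inertia groups of $L/\Q$ at $q$ have order dividing $p$, and $p>J$. So $L$ is unramified at $q$.
Hence $L\subset M$, and $q$ splits completely in $M$.
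\end{Proof}

\begin{proposition}\label{dense}
The image of $\rho$ is Zariski dense in $\G$. After conjugation, the same holds for $\rho_\ell$.
\end{proposition}

\begin{Proof}
The projective image of $\rho$ is infinite, as the Hodge--Tate weights are distinct. Let
$\mathfrak h\neq0$ be the Lie algebra of its Zariski closure, and let $H\subset\Gad$ be the stabiliser
of $\mathfrak h$. The homomorphism $G_\Q\rightarrow H/H^0$ cuts out a field $L$ of degree at most $J$,
unramified outside $S$. Every representation of $\mathrm{Gal}(L/\Q)$ is an algebraic representation
of the Zariski closure of $\rho(G_\Q)$. It therefore lies in the tensor category generated by $\rho$,
and is crystalline at $p$. A crystalline representation with finite image is unramified, so $L$ is
unramified at $p$.

By Lemma~\ref{deep}, the group $H^0$ contains the image of $G_q$. As in the proof of
Proposition~\ref{large}(1), we deduce that $H=\Gad$ and that the projective image is Zariski dense.
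The Zariski closure of $\rho(G_\Q)$ thus contains $\Gsc$. It is all of $\G$, because $\mu$ has infinite
order.

By theorems of Serre, the component group of the algebraic monodromy group in a compatible system of
semisimple representations does not depend on the prime, and nor does the conjugacy class of its
maximal torus in the general linear group (\cite{Se}; see also \cite{LP1}, \S6 and \cite{BLGGT},
Lemma~5.3.1). So the Zariski closure of $\rho_\ell(G_\Q)$ is connected and reductive, with a maximal
torus conjugate to $\mathbb{G}_m\cdot T$. It has property $(*)$, and Corollary~\ref{connected}(2)
applies.
\end{Proof}

After a further conjugation, $\rho_\ell$ takes values in the points of $\G$ over the integers of a
finite extension of $\Q_\ell$ (\cite{BHKT}, Theorem~4.8). Let
$$\Gamma\subset\Gad(\overline\F_\ell)$$
be the projective image of its reduction. A non-scalar element of prime order different from $\ell$
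has the same order in $\Gamma$, since its distinct eigenvalues remain distinct on reduction.

\begin{proposition}\label{sandwich}
The group $\Gamma$ is isomorphic to $E_7(\ell^k)$ or $\Gad(\F_{\ell^k})$ for some multiple $k$ of $t$.
\end{proposition}

\begin{Proof}
By Lemmas~\ref{unram} and~\ref{deep}, every normal subgroup of $\Gamma$ of index at most $J$ contains
the image of $G_q$, and so has property $(*)$. Proposition~\ref{large}(2) gives the description of
$\Gamma$.

By Proposition~\ref{rho0}(6), Lemma~\ref{local}(1) and (\ref{WD}), the image of $I_u$ in $\Gamma$ has
order $m$. Every exponent $d$ in (\ref{order}) divides $2520$, so $m$ divides $\ell^{2520k}-1$. As
$\ell$ has order $2520\,t$ modulo $m$, we see that $t$ divides $k$.
\end{Proof}

\begin{proposition}\label{simple}
The group $\Gamma$ is isomorphic to $E_7(\ell^k)$.
\end{proposition}

\begin{Proof}
The two groups in Proposition~\ref{sandwich} coincide when $\ell=2$, so suppose that $\ell$ is odd. We
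must show that any character $\chi:G_\Q\rightarrow\{\pm1\}$ which factors through $\Gamma$ is trivial.
We use the following observation. If the eigenvalues of $\rho_\ell(g)$ all have the same reduction,
then the image of $g$ in $\Gamma$ has $\ell$-power order, and so $\chi(g)=1$.

\noindent{\em Step I: the primes in $P$.} Let $v\in P$, so that $v\equiv1\pmod\ell$. By
Lemma~\ref{local}(4) and (\ref{WD}), the observation applies to $\phi_v$ and to every element of
$I_v$. Thus $\chi$ is trivial on $G_v$. It is also unramified at $q$, where inertia has odd order. By
Lemma~\ref{unram}, it is unramified outside $S_0$. The definition of $P$ now forces $\chi$ to factor
through $\mathrm{Gal}(E(\zeta_{p\ell})/\Q)$.

It follows that $\chi$ is the product of a character of $\mathrm{Gal}(E/\Q)$ and a Dirichlet
character modulo $p\ell$. Raising to an odd power, we may assume that both have $2$-power order. By
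Proposition~\ref{rho0}(1), the first factor is $1$ or $\eta^7=\omega^{(p-1)/2}\chi_r$; it cannot have
order divisible by $4$, as $\eta^7$ is odd and so is not a square. The second factor therefore has
order at most $2$. Write $\chi_\ell$ for the quadratic character of conductor $\ell$. Since $\chi$ is
unramified at $p$, we find that
$$\chi\in\{1,\ \chi_r,\ \chi_\ell,\ \chi_r\chi_\ell\}.$$

\noindent{\em Step II: the primes $r_1$ and $r_2$.} Let $g$ be an element of the Weil group at $r_i$
with $\rho_0(g)=1$. By Lemma~\ref{local}(3), the element $\rho(g)$ is scalar. So $\chi(g)=1$, by
(\ref{WD}) and the observation. Thus $\chi|_{G_{r_i}}$ factors through the dihedral group
$\rho_0(G_{r_i})$, and is equal to $1$ or $\eta|_{G_{r_i}}$.

As $r_i$ is a non-residue modulo $\ell$, we have $\chi_\ell|_{G_{r_i}}=\kappa$. By (\ref{etalocal}),
the restrictions of the three non-trivial candidates are as follows.
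$$\begin{array}{c|ccc}
 & \chi_r & \chi_\ell & \chi_r\chi_\ell\\ \hline
G_{r_1} & \eta & \kappa & \kappa\eta\\
G_{r_2} & \kappa\eta & \kappa & \eta
\end{array}$$
The character $\eta$ is ramified at $r_i$, so $\kappa$ and $\kappa\eta$ are different from $1$ and
$\eta$. Each column contains one of them, and hence $\chi=1$.
\end{Proof}

\section{Applications to the inverse Galois problem}

Theorem~\ref{main2} follows from Propositions~\ref{dense}, \ref{sandwich} and~\ref{simple}, since
$\rho_\ell$ lies in the compatible system provided by Theorem~\ref{blggt}. The fixed field of the
kernel of $G_\Q\rightarrow\Gamma$ has Galois group $E_7(\ell^k)$, which proves Theorem~\ref{main}.
Letting $t$ vary, we can also change the base field.

\begin{corollary}\label{numberfield}
Let $K$ be a number field and $\ell$ a prime. Then $E_7(\ell^k)$ is a Galois group over $K$ for
infinitely many $k$.
\end{corollary}

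\begin{Proof}
Theorem~\ref{main} gives extensions $L/\Q$ with group $E_7(\ell^k)$ for arbitrarily large $k$. Let
$\widetilde K$ be the Galois closure of $K$ over $\Q$. As $\mathrm{Gal}(L/\Q)$ is simple, we have
$L\cap\widetilde K=\Q$ as soon as $[L:\Q]>[\widetilde K:\Q]$. Then
$\mathrm{Gal}(LK/K)\cong E_7(\ell^k)$.
\end{Proof}

\begin{remark}\rm
As in \cite{Wie}, \cite{KLS1} and~\cite{KLS2}, the proof does not determine $k$. Nor does it extend to
the three remaining exceptional types. The groups $F_4$ and $E_8$ have no non-trivial representation
whose weights all have multiplicity one, so Theorem~\ref{blggt} cannot be applied. For $E_6$, the Weyl
group does not contain $-1$, and complex conjugation in an odd representation must act by an outer
automorphism.
\end{remark}

\end{document}
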